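\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{section}
\let\on=\operatorname
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\F{\mathcal F}
\def\ep{\varepsilon}

\title{On the secondary classes of foliations with zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\F$ be a smooth foliation of arbitrary codimension $n$ on a closed
manifold. It is shown that if the geometric entropy of $\F$ is zero, then the
Godbillon--Vey class and, more generally, all residual secondary classes of
$\F$ vanish. This was known for $n=1$. Consequently, for a closed oriented
manifold $M$, the Bott cocycles on $\on{Diff}_+M$ and their residual analogues
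of higher degree are trivial on every finitely generated subgroup of zero
entropy.
\end{abstract}
\maketitle

\section{Introduction}
Let $V$ be a closed manifold with a foliation $\F$ of codimension $n$. Write
$W_n$ for the Lie algebra of formal vector fields in $n$ variables and
$\Delta:H^*(W_n,\on O(n))\to H^*(V,\R)$ for the characteristic homomorphism of
$\F$. Its values in degrees greater than $2n$ are the secondary classes of
$\F$. Such a class is called \emph{residual} if it comes from a cocycle
containing a product of Chern forms of the maximal degree $2n$ (see
\ref{residual}). The Godbillon--Vey class is residual, and for $n\le2$ so is
every secondary class. Write $h(\F)$ for the geometric entropy of Ghys, Langevin
and Walczak (\cite{GLW}).

This paper is concerned with the question whether a nonzero Godbillon--Vey
class, or another residual class, forces $h(\F)>0$. For $n=1$ the answer is
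affirmative. By Duminy's theorem (\cite{Du}, see also \cite{HL}) there is a
resilient leaf, and by \cite{GLW} a resilient leaf gives positive entropy. In
higher codimension the closest results are those of Hurder and Katok
(\cite{H1}, \cite{HK}). The residual classes vanish if almost all leaves have
subexponential growth, and also if the transverse derivative grows
subexponentially almost everywhere. Those of degree greater than $2n+1$ vanish
if $\F$ is amenable. These results do not decide the question. Foliations of
zero entropy can be nonamenable and have leaves of exponential growth, and for
$n>1$ the growth of a derivative along a path need not move nearby points a
definite distance apart. The relation between secondary classes and entropy for
$n>1$ is among the open problems discussed in the surveys \cite{H2}, \cite{H3},
and we know of no solution in the literature.

We prove that, for every $n$, the equality $h(\F)=0$ implies the vanishing of
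all residual classes. For transversely oriented foliations this includes the
residual classes which contain the Euler class. For $n\ge3$ there are also
nonresidual secondary classes, and we prove nothing about them.

We represent the classes by a construction of Losik (\cite{Lo}), which extends that
of Bott (\cite{Bo}). A cocycle of $W_n$ gives an invariant form on the space of
frames of infinite order. Descent in a double complex, by linear interpolation
of Riemannian metrics, turns this form into a cocycle on diffeomorphisms. We use
only this construction, not the injectivity statements of \cite{Lo} (on which
see \cite{Na}). We apply it to the holonomy pseudogroup. For a residual class
the resulting cocycle involves only first derivatives of the holonomy, and it
may be changed by measurable coboundaries. It remains to produce such
coboundaries from the vanishing of entropy. In degree $2n+1$ a volume count is
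enough. In higher degrees we introduce a random walk on the transversal which is
reversible with respect to Lebesgue measure, although the holonomy need not
preserve any measure. We show that its Lyapunov exponent is at most the entropy.
A zero exponent then yields almost invariant measures on the flags of the normal
bundle, and these give the coboundaries.

Section \ref{prel} fixes the notation for entropy and for residual cocycles.

In section \ref{cocycles} we carry out the descent (Theorem \ref{descent}) and
obtain two estimates for characteristic numbers (Corollary \ref{estimates}).
These estimates are forms of the localization principle of Duminy and
Heitsch--Hurder (\cite{Du}, \cite{HH}) and of the vanishing criteria of
\cite{HK}. We prove them in the form needed here.

Section \ref{entropy} contains the new dynamical results (Theorems
\ref{jacobian} and \ref{exponent}), the main theorem (Theorem \ref{main}), and
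its application to diffeomorphism groups (Corollary \ref{groups}).

All manifolds and foliations are of class $C^\infty$, although the dynamical
estimates use only two derivatives. We denote by $(G,K)$ the pair
$(\on{GL}_n(\R),\on O(n))$. If $\F$ is transversely oriented, $(G,K)$ may also
be the pair $(\on{GL}^+_n(\R),\on{SO}(n))$.

\section{Preliminaries}\label{prel}
\subsection{The holonomy pseudogroup and its entropy}\label{pseudo}
Fix a finite regular atlas of $\F$. It consists of submersions
$f_a:U_a\to T_a$ onto open balls of diameter $1$ in $\R^n$, and diffeomorphisms
$$
g_{ab}:f_b(U_a\cap U_b)\to f_a(U_a\cap U_b),\qquad f_a=g_{ab}\circ f_b.
$$
Choose a partition of unity $\{\rho_a\}$ with compact supports
$V_a\subset U_a$. Let $T$ be the disjoint union of the $T_a$, points of
different balls being at distance $1$. Let $dx$ be Lebesgue measure on $T$,
normalized to total mass $1$.

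Let $\Sigma$ consist of the identity $1$ of $T$ and the nonempty maps $g_{ab}$
with $a\ne b$. For a word $g=s_k\cdots s_1$ in $\Sigma$ and a point $x$ put
$x_i=s_i\cdots s_1x$ whenever this is defined, and put $Jg=|\det Dg|$. Two
points are $(k,\ep)$-separated if some word of length $k$ is defined at both and
sends them to points at distance at least $\ep$. Let $N(k,\ep)$ be the largest
cardinality of a set of pairwise $(k,\ep)$-separated points, and put
$$
h=\lim_{\ep\to0}\limsup_{k\to\infty}\frac1k\log N(k,\ep).
$$
By \cite{GLW}, $h=0$ if and only if $h(\F)=0$.

We shall need weights on the generators. For $s=g_{ab}$, $a\neq b$, take a
continuous function $\chi_s\ge0$ with compact support in the domain of $s$,
positive on $f_b(V_a\cap V_b)$. Put
$$
p_s=\eta\,\bigl(\chi_s+(\chi_{s^{-1}}\circ s)Js\bigr)\quad(s\ne1),
\qquad p_1=1-\sum_{s\ne1}p_s,
$$
where the constant $\eta>0$ is so small that $p_1\ge\frac12$. All $p_s$ are
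uniformly continuous on $T$, and
\begin{equation}\label{balance}
p_s(x)=p_{s^{-1}}(sx)Js(x),\quad\text{that is,}\quad
s_*(p_s\,dx)=p_{s^{-1}}\,dx.
\end{equation}
Let $Z_s$ be the support of $p_s$. Then $Z_1=T$, the other $Z_s$ are compact,
and $s(Z_s)=Z_{s^{-1}}$. A word $s_k\cdots s_1$ is \emph{admissible} at $x$ if
$x_{i-1}\in Z_{s_i}$ for $i=1,\dots,k$.

\subsection{Residual cocycles}\label{residual}
We follow the notation of \cite{Lo}; for the facts recalled here see \cite{Fu}.
The cochains $c^i,c^i_j,c^i_{jk},\dots$ on $W_n$ are the derivatives at $0$ of
the components of a formal vector field. The Chern cocycle $\Psi_p$ is the trace
of the $p$th power of the matrix $(\sum_kc^i_{jk}\wedge c^k)$. If
$r_1+\dots+r_k=n$, the cocycle $\Psi_{r_1}\wedge\dots\wedge\Psi_{r_k}$ is
divisible by $c^1\wedge\dots\wedge c^n$.

Let $X=G/K$ be the convex cone of inner products on $\R^n$. The elements
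$\beta\in C^r(\mathfrak{gl}_n(\R),K)$ are the $G$-invariant $r$-forms on $X$.
They are closed, since $X$ is a symmetric space. Regard $\beta$ as a cochain of
$W_n$ written in terms of the $c^i_j$. Then $d\beta$ lies in the ideal
generated by $c^1,\dots,c^n$, and so
\begin{equation}\label{c}
c=\beta\wedge\Psi_{r_1}\wedge\dots\wedge\Psi_{r_k},\qquad
r_1+\dots+r_k=n,\quad r=\deg\beta\ge1,
\end{equation}
is a cocycle of $C^*(W_n,K)$. The linear combinations of such cocycles, their
classes, and the images of these classes under $\Delta$ are called
\emph{residual}.

The Vey basis of $H^*(W_n,\on O(n))$ in degrees greater than $2n$ consists of
products
$$
\Lambda_{p_1}\wedge\dots\wedge\Lambda_{p_l}\wedge
\Psi_{r_1}\wedge\dots\wedge\Psi_{r_k},
$$
where the $p_1<\dots<p_l\le n$ are odd, $d\Lambda_p=\Psi_p$, and
$n-p_1<r_1+\dots+r_k\le n$. Those with $r_1+\dots+r_k=n$ are residual. They
include all basic cocycles with $p_1=1$, and hence all basic cocycles if
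$n\le2$. The class of $\Lambda_1\wedge\Psi_1^n$ is a nonzero multiple of the
Godbillon--Vey class.

Denote by $Y$ the compact manifold of complete flags in $\R^n$.

\begin{lemma}\label{primitive}
Let $\beta$ be a $G$-invariant $r$-form on $X$.
\begin{enumerate}
\item If $r=1$, then $\beta$ is a multiple of $d\log\det$.
\item If $r\ge2$, there is a smooth $G$-equivariant family of $(r-1)$-forms
$\alpha_\xi$ on $X$, $\xi\in Y$, such that $d\alpha_\xi=\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathfrak a$ be the space of diagonal matrices. Every permutation of the
diagonal entries is induced by an element of $K$. Hence the restriction of
$\beta$ to $\mathfrak a$ is invariant under permutations. So it is zero for
$r\ge2$ and is a multiple of the trace for $r=1$. Every symmetric matrix is
$K$-conjugate to a diagonal one, which gives (1).

Let $P\subset G$ be the stabilizer of the standard flag $\xi_0$. Its identity
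component acts simply transitively on $X$. Thus $\beta$ may be viewed as a
cocycle of the Lie algebra $\mathfrak p$ of upper triangular matrices. Put
$H=\on{diag}(n,\dots,1)$. The operator $\on L_H=d\,\on i_H+\on i_H\,d$ on
$\bigwedge\mathfrak p^*$ is diagonalizable and commutes with $d$. Its kernel is
$\bigwedge\mathfrak a^*$, because the weights of $H$ on strictly upper
triangular matrices are positive. For $r\ge2$ the component of $\beta$ in this
kernel is its restriction to $\mathfrak a$, which is zero. Therefore
$\alpha=\on i_H\on L_H^{-1}\beta$ satisfies $d\alpha=\beta$. Diagonal matrices
with entries $\pm1$ commute with $H$, so $\alpha$ is $P$-invariant. Put
$\alpha_{g\xi_0}=g_*\alpha$.
\end{proof}

\subsection{Frames of infinite order and the characteristic homomorphism}
\label{frames}
The space $S(T)$ of frames of infinite order of $T$ carries the
Gelfand--Kazhdan form $\omega$. This form has values in $W_n$, satisfies the
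Maurer--Cartan equation, and is invariant under local diffeomorphisms. Hence the
bundles $f_a^*S(T_a)$ glue to a bundle $S(\F)\to V$, and each cocycle
$c\in C^*(W_n,K)$ defines a closed form $\omega_c$ on $S(\F)/K$. The bundle
$S(\F)/K\to V$ has a section $\sigma$, and $\Delta(c)$ is the class of
$\sigma^*\omega_c$ (\cite{BR}, \cite{BH}).

The section $\sigma$ determines a metric $\mu$ on the normal bundle $Q$ of $\F$.
In the chart $f_a$ this metric is a map $U_a\to X$. Each plaque of $U_a$ is sent
by $\sigma$ into one fibre of $S(T_a)/K\to T_a$. On that fibre $\omega_\beta$ is
the pullback of $\beta$ from $X$. So the restriction of $\sigma^*\omega_\beta$
to a plaque is $\mu^*\beta$.

For the cocycle \eqref{c}, let $\Psi$ be the closed $2n$-form on $V$
corresponding to $\Psi_{r_1}\wedge\dots\wedge\Psi_{r_k}$. On $U_a$ it is
divisible by $df_a^1\wedge\dots\wedge df_a^n$. Therefore, for a form $\theta$
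defined only along the leaves, the product $\theta\wedge\Psi$ is a well defined
form on $V$, and
\begin{equation}\label{leafwise}
d(\theta\wedge\Psi)=d_\F\theta\wedge\Psi,
\end{equation}
where $d_\F$ is the differential along the leaves.

\section{Cocycles on the holonomy pseudogroup}\label{cocycles}
\subsection{The descent}
Fix a cocycle $c$ of the form \eqref{c}. Fix also a closed form $\psi$ on $V$ of
degree $\dim V-2n-r$, twisted by the orientation bundle of $V$. By Poincar\'e
duality, $\Delta(c)=0$ if and only if $\int_V\Delta(c)\wedge\psi=0$ for all such
$\psi$.

Let $\mu^0,\dots,\mu^p$ be metrics on $Q$ over an open set $U$, and let
$\triangle^p$ be the standard simplex. In a chart, $\sum t_i\mu^i$ is a map
$\triangle^p\times U\to X$. Pull back $\beta$, restrict to the products of
$\triangle^p$ with plaques, and integrate over $\triangle^p$. The result is a
leafwise $(r-p)$-form $\beta(\mu^0,\dots,\mu^p)$. It does not depend on the
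chart, since $\beta$ is invariant and the matrices $Dg_{ab}$ are constant along
plaques. By Stokes' formula,
\begin{equation}\label{stokes}
d_\F\beta(\mu^0,\dots,\mu^p)
=\pm\sum_{i=0}^p(-1)^i\beta(\mu^0,\dots,\widehat{\mu^i},\dots,\mu^p),
\end{equation}
where the sign depends only on $p$ and $r$. For $p=r+1$ the left side is zero.

Let $\mu_a$ be the Euclidean metric of the chart $f_a$. These metrics are
constant along plaques in every chart. Hence
$\beta(\mu_{a_0},\dots,\mu_{a_p})=0$ for $p<r$, while
$$
b_{a_0\dots a_r}=\beta(\mu_{a_0},\dots,\mu_{a_r})
$$
is a function on $U_{a_0}\cap\dots\cap U_{a_r}$ which depends only on the
derivatives $Dg_{a_ia_0}\circ f_{a_0}$. This is the cocycle of the holonomy
pseudogroup associated with $c$.

Call a \v Cech cochain $u$ of degree $p$ \emph{basic} if each
$u_{a_0\dots a_p}$ is a bounded function on $V_{a_0}\cap\dots\cap V_{a_p}$ of
the form $\bar u\circ f_{a_0}$, with $\bar u$ Borel. Denote by $\delta$ the
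\v Cech differential. For a basic cochain $u$ of degree $r$ put
$$
I(u)=\sum_{a_0,\dots,a_r}\int_Vu_{a_0\dots a_r}\,
\rho_{a_0}\,d\rho_{a_1}\wedge\dots\wedge d\rho_{a_r}\wedge\Psi\wedge\psi .
$$

\begin{theorem}\label{descent}
The following statements hold.
\begin{enumerate}
\item $\int_V\Delta(c)\wedge\psi=\pm I(b)$.
\item $I(\delta u)=0$ for every basic cochain $u$ of degree $r-1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Consider the double complex of \v Cech cochains of the cover $\{U_a\}$ with
values in differential forms. Its elements
$$
(v_p)_{a_0\dots a_p}=\beta(\mu,\mu_{a_0},\dots,\mu_{a_p})\wedge\Psi,
\qquad 0\le p\le r-1,
$$
satisfy, by \ref{frames}, \eqref{leafwise} and \eqref{stokes},
\begin{equation}\label{zigzag}
dv_0=\pm\sigma^*\omega_c,\qquad
dv_p=\pm\delta v_{p-1}\quad(0<p<r),\qquad
\delta v_{r-1}=b\,\Psi .
\end{equation}
For a $p$-cochain $v$ define a form on $V$ by
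$$
\Pi v=\sum\rho_{a_0}\,d\rho_{a_1}\wedge\dots\wedge d\rho_{a_p}
\wedge v_{a_0\dots a_p}.
$$
Since $\sum\rho_a=1$ and $\sum d\rho_a=0$, we have
\begin{equation}\label{collate}
\Pi\delta v=\sum d\rho_{a_0}\wedge\dots\wedge d\rho_{a_p}\wedge
v_{a_0\dots a_p}.
\end{equation}
Thus $d\Pi v=\Pi\delta v+(-1)^p\Pi dv$. Applying this successively to
$v_0,\dots,v_{r-1}$ and using \eqref{zigzag}, we see that $\sigma^*\omega_c$
differs from $\pm\Pi(b\Psi)$ by an exact form. This proves (1).

The identity \eqref{collate} is algebraic and holds for basic cochains as well.
It shows that $I(\delta u)$ is a sum of integrals
$\int_V(\bar u\circ f_{a_0})\,d\theta$, where
$$
\theta=\rho_{a_0}\,d\rho_{a_1}\wedge\dots\wedge d\rho_{a_{r-1}}
\wedge\Psi\wedge\psi
$$
has compact support in $U_{a_0}$. If $\bar u$ is smooth, then
$d(\bar u\circ f_{a_0})\wedge\Psi=0$, so the integral vanishes. A bounded Borel
function is almost everywhere the limit of a bounded sequence of smooth
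functions. Hence (2) follows by dominated convergence.
\end{proof}

Let $\nu=(\nu_x)_{x\in T}$ be a Borel family of probability measures on $Y$.
Its deviation from invariance is measured by
$$
\on{def}(\nu)=\sum_{s\in\Sigma}\int_Tp_s(x)\,
\|Ds(x)_*\nu_x-\nu_{sx}\|\,dx,
$$
where the norm is the total variation.

\begin{corollary}\label{estimates}
There is a constant $C$, independent of $F$, $\tau$ and $\nu$, with the
following properties.
\begin{enumerate}
\item Let $r=1$. Suppose that a Borel function $F\ge1$ on $T$ is finite almost
everywhere and that, for every $s\in\Sigma$ and almost every $x\in Z_s$,
\begin{equation}\label{tempered}
|\log Js(x)+\log F(sx)-\log F(x)|\le\tau.
\end{equation}
Then $|\int_V\Delta(c)\wedge\psi|\le C\tau$.
\item Let $r\ge2$. Then $|\int_V\Delta(c)\wedge\psi|\le C\on{def}(\nu)$ for
every family $\nu$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) By Lemma \ref{primitive} we may take $\beta=-\frac12d\log\det$. Then
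$b_{aa'}=\log Jg_{aa'}\circ f_{a'}$. Put $u^j_a=-\min(\log F,j)\circ f_a$. By
Theorem \ref{descent}, $I(b)=I(b+\delta u^j)$. Truncation does not increase
differences, so by \eqref{tempered} the cochains $\delta u^j$ are bounded almost
everywhere, uniformly in $j$. As $j\to\infty$, the cochains $b+\delta u^j$
converge almost everywhere to a cochain bounded by $\tau$. Dominated convergence
gives the estimate.

(2) For $y\in U_a$, transfer $\nu_{f_a(y)}$ by the chart $f_a$ to a measure
$\nu_a(y)$ on the flags of $Q_y$. By equivariance, each flag $\xi$ of $Q_y$
defines a form $\alpha_\xi$ on the cone of inner products on $Q_y$. Put
$$
\alpha_a(y)=\int\alpha_\xi\,d\nu_a(y)(\xi),\qquad
u_{a_0\dots a_{r-1}}(y)=\int_{[\mu_{a_0},\dots,\mu_{a_{r-1}}]}\alpha_{a_0}(y),
$$
where the brackets denote the linear simplex in this cone. Over the compact sets
$V_{a_0}\cap\dots\cap V_{a_{r-1}}$ these simplices form compact families, and
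$Y$ is compact. Hence $u$ is basic. Since $d\alpha_a(y)=\beta$, Stokes' formula
gives
$$
(b-\delta u)_{a_0\dots a_r}
=\int_{[\mu_{a_1},\dots,\mu_{a_r}]}(\alpha_{a_0}-\alpha_{a_1}).
$$
The right side is bounded by a constant times $\|\nu_{a_0}-\nu_{a_1}\|$. The
image under $f_{a_1}$ of the volume of $V_{a_0}\cap V_{a_1}$ has bounded
density. For $a_0\ne a_1$ the weight of $g_{a_0a_1}$ has a positive minimum on
$f_{a_1}(V_{a_0}\cap V_{a_1})$. Therefore
$|I(b)|=|I(b-\delta u)|\le C\on{def}(\nu)$.
\end{proof}

\section{The entropy estimates}\label{entropy}
\subsection{The growth of Jacobians}
Below $\ep<1$ is always so small that, for $s\ne1$, the closed
$3\ep$-neighborhood of $Z_s$ in $\R^n$ lies in the domain of $s$.

\begin{lemma}\label{bowen}
For each $k$ there is a partition of $T$ into at most $N(k,\ep)$ Borel sets $B$,
each with a marked point $z\in T$, having the following property. If a word of
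length $k$ is admissible at some point of $B$, then it is defined at $z$ and at
every $y\in B$, and $|y_i-z_i|<\ep$ for $0\le i\le k$.
\end{lemma}
\begin{proof}
Take a maximal $(k,\ep)$-separated set. Assign to each point of $T$ the first
point $z$ of this set from which it is not separated. This defines the
partition.

Let $s_k\cdots s_1$ be admissible at $x\in B$, and let $y\in B$. Suppose that
$y_i$ and $z_i$ are defined. Since $1\in\Sigma$, words shorter than $k$ cannot
separate $x$ or $y$ from $z$ either. So $x_i$ and $y_i$ are both within $\ep$ of
$z_i$. If $i<k$, then $y_i$ and $z_i$ are within $2\ep$ of
$x_i\in Z_{s_{i+1}}$, and $s_{i+1}$ is defined at both. The lemma follows by
induction on $i$.
\end{proof}

The volume count in the next proof is in the spirit of Misiurewicz and Przytycki
(\cite{MP}). The definition of $F$ is the tempering procedure of \cite{HK}.

\begin{theorem}\label{jacobian}
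For every $\tau>h$ there is a Borel function $F\ge1$, finite almost everywhere,
which satisfies \eqref{tempered}.
\end{theorem}
\begin{proof}
Let $T(k)$ be the set of points $x$ at which some admissible word $g$ of length
$k$ has $Jg(x)\ge e^{\tau k}$. Suppose that a set $B$ of Lemma \ref{bowen}
contains such a point. The same word $g$ is then defined on all of $B$, and the
orbits of any two points of $B$ stay within $2\ep$ of each other. Hence
$Jg\ge e^{(\tau-C_1\ep)k}$ on $B$, where $C_1$ depends only on the derivatives
of the functions $\log Js$ near $Z_s$. Since $g$ is injective,
$\int_BJg\,dx\le1$. Thus $B$ has measure at most $e^{-(\tau-C_1\ep)k}$, and
$T(k)$ has measure at most $N(k,\ep)e^{-(\tau-C_1\ep)k}$.

Choose $\ep$ with $\tau-C_1\ep>h$. These bounds are then summable in $k$, so
almost every point lies in only finitely many $T(k)$. Consequently
$$
F(x)=\sup\{e^{-\tau k}Jg(x):\ k\ge0,\ g\text{ of length }k
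\text{ admissible at }x\}
$$
is finite almost everywhere, and $F\ge1$. For $x\in Z_s$ we have
$F(x)\ge e^{-\tau}Js(x)F(sx)$. The same inequality for $s^{-1}$ at
$sx\in Z_{s^{-1}}$ completes the proof of \eqref{tempered}.
\end{proof}

\subsection{A reversible random walk and its exponent}
Choose $x\in T$ according to $dx$. Having reached $x_{i-1}$, choose the letter
$s_i$ with probability $p_{s_i}(x_{i-1})$. Thus a word $g=s_k\cdots s_1$ is
chosen at $x$ with probability
$$
p(x,g)=\prod_{i=1}^kp_{s_i}(x_{i-1}),
$$
which is zero unless $g$ is admissible at $x$. By \eqref{balance} the walk is
stationary, and its law is preserved by the reversal $(x,g)\mapsto(gx,g^{-1})$.
Writing $\E$ for the expectation over walks of length $k$, we therefore have
\begin{equation}\label{ak}
\lambda_k:=\E\log\|Dg(x)\|=\E\log\|Dg(x)^{-1}\|\ge0.
\end{equation}
By stationarity the sequence $\lambda_k$ is subadditive. Put
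$\lambda=\lim\lambda_k/k$.

We shall prove that $\lambda\le h$. For a single diffeomorphism with a smooth
invariant measure this inequality follows from Pesin's formula (\cite{Pe}). Here
the choice of the next map depends on the point, and we argue directly. The
subdivision of curves in the next lemma is a $C^2$ version of Yomdin's method
(\cite{Yo}), in the pointwise form used by Burguet (\cite{Bu}).

Fix $L\ge1$. Cut a word $g$ of length $k=lL$ into blocks of length $L$, so that
$g=w_l\cdots w_1$, and put
$$
\Phi(x,g)=\|Dg(x)\|^3\prod_{i=1}^l\|Dw_i(w_{i-1}\cdots w_1x)\|^{-2}.
$$

\begin{lemma}\label{curves}
For fixed $L$ and all sufficiently small $\ep$ there is a constant $C_2$ with
the following property. Let $k=lL$, let $B$ be one of the sets of Lemma
\ref{bowen}, let $g$ be a word of length $k$, and let $E$ be the set of points
of $B$ at which $g$ is admissible. Then
$$
\int_E\Phi(x,g)\,dx\le C_2\,640^l.
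$$
\end{lemma}
\begin{proof}
Extend the letter $1$ to the copy of $\R^n$ containing each $T_a$. There are
$\varrho>0$ and $R\ge1$, depending on $L$, such that a word $w$ of length $L$
admissible at $x$ is defined on the ball of radius $\varrho$ about $x$ and
satisfies there $\|D^2w\|\le R$ and $\|Dw\|\ge1/R$. Assume that $5\ep<\varrho$
and $10R^2\ep<1$.

We may suppose $E$ nonempty. Let $z$ be the marked point of $B$, and put
$z^i=w_i\cdots w_1z$ and $A_i=\|Dw_i(z^{i-1})\|$. On the ball of radius $4\ep$
about $z^{i-1}$ the map $w_i$ is defined, and
\begin{equation}\label{block}
A_i/2\le\|Dw_i\|\le2A_i,\qquad \ep\|D^2w_i\|\le A_i/10.
\end{equation}

Let $\gamma_0$ be a straight line parametrized by arc length, with direction
$e$. Put $\gamma_i=w_i\circ\gamma_{i-1}$ wherever this is defined, and put
$E_0=\gamma_0^{-1}(E)$. Call $\gamma_i$ \emph{regular} on a compact interval
$\mathcal I$ if it is defined there and
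$$
|\mathcal I|\sup_{\mathcal I}|\gamma_i''|
\le\tfrac1{10}\inf_{\mathcal I}|\gamma_i'|.
$$
This property passes to subintervals. If it holds and
$v=\inf_{\mathcal I}|\gamma_i'|$, then $|\gamma_i'|\le1.1v$ on $\mathcal I$, and
the endpoints of the arc are at distance at least $0.9v|\mathcal I|$. Call
$\mathcal I$ \emph{$i$-good} if it meets $E_0$, the curve $\gamma_i$ is regular
on it, and the arc $\gamma_i(\mathcal I)$ has length at most $3\ep$. Such an arc
lies within $4\ep$ of $z^i$. We claim that, for every $i$-good interval,
\begin{equation}\label{claim}
\int_{\mathcal I\cap E_0}
\frac{|\gamma_l'|^3}{|\gamma_i'|^2A_{i+1}^2\cdots A_l^2}\,dt
\le3\ep\cdot160^{\,l-i}.
\end{equation}

For $i=l$ this is the bound on the length of the arc. Let $i<l$, and assume
\eqref{claim} for $i+1$. Let $\mathcal I$ be $i$-good and of positive length.
Put $A=A_{i+1}$ and $v=\inf_{\mathcal I}|\gamma_i'|$. We have
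$v|\mathcal I|\le3\ep$. So, by \eqref{block}, on $\mathcal I$
$$
|\gamma_{i+1}''|\le2A|\gamma_i''|+\frac A{10\ep}|\gamma_i'|^2
\le\frac{Av}{|\mathcal I|}.
$$
The ratio $q=|\gamma_{i+1}'|/(A|\gamma_i'|)$ takes values in $(0,2]$. For
$j\ge0$ let $E(j)$ be the set of points of $\math I\cap E_0$ at which
$2^{-j}<q\le2^{1-j}$.

Divide $\mathcal I$ into $20\cdot2^j$ equal intervals, and let $\mathcal I'$ be
one which meets $E(j)$. Then
$|\mathcal I'|\sup|\gamma_{i+1}''|\le2^{-j}Av/20$, while
$|\gamma_{i+1}'|\ge2^{-j}Av$ at some point of $\mathcal I'$. Hence
$\gamma_{i+1}$ is regular on $\mathcal I'$. Let $\mathcal I''$ be the smallest
closed interval containing $\mathcal I'\cap E_0$. By Lemma \ref{bowen} its
endpoints are sent by $\gamma_{i+1}$ within $\ep$ of $z^{i+1}$. So the arc
$\gamma_{i+1}(\mathcal I'')$ has length at most $2\ep\cdot1.1/0.9<3\ep$, and
$\mathcal I''$ is $(i+1)$-good.

The integrand of \eqref{claim} for $i$ equals $q^2$ times the integrand for
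$i+1$. Therefore the integral over $\mathcal I\cap E_0$ is at most
$$
\sum_{j\ge0}20\cdot2^j\cdot4^{1-j}\cdot3\ep\cdot160^{\,l-i-1}
=3\ep\cdot160^{\,l-i}.
$$
This proves \eqref{claim}.

If $E_0$ is nonempty, the smallest closed interval containing it is $0$-good.
Apply \eqref{claim} with $i=0$, and integrate over the lines parallel to $e$.
This bounds $\int_E|Dg(x)e|^3\prod A_i^{-2}\,dx$ by a constant times $160^l$.
Now let $e$ run through the standard basis of $\R^n$. Use the inequality
$\|Dg\|\le\sqrt n\max_e|Dg\,e|$ and the lower bound $\|Dw_i\|\ge A_i/2$ of
\eqref{block}, which costs a factor $4^l$.
\end{proof}

\begin{theorem}\label{exponent}
The exponent of the walk satisfies $\lambda\le h$.
\end{theorem}
\begin{proof}
Fix $L$, take $\ep$ as in Lemma \ref{curves}, and let $k=lL$. Let $\kappa(\ep)$
be a common modulus of continuity of the functions $p_s$. Consider a set $B$ of
Lemma \ref{bowen} with marked point $z$. If $g$ is admissible at $x\in B$, then
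$g$ is defined at $z$, and
$$
p(x,g)\le\bar p(g):=\prod_{i=1}^k\bigl(p_{s_i}(z_{i-1})+\kappa(\ep)\bigr).
$$
Summing over the last letter first, we find that the sum of $\bar p(g)$ over all
words of length $k$ defined at $z$ is at most $(1+|\Sigma|\kappa(\ep))^k$. By
Lemma \ref{curves},
$$
\E\,\Phi\le N(k,\ep)\,(1+|\Sigma|\kappa(\ep))^k\,C_2\,640^l.
$$
On the other hand, Jensen's inequality and stationarity give
$$
\log\E\,\Phi\ge\E\log\Phi=3\lambda_k-2l\lambda_L.
$$
Divide by $k$ and let $l\to\infty$. We obtain
$$
3\lambda-\frac{2\lambda_L}L\le
h+\log(1+|\Sigma|\kappa(\ep))+\frac{\log640}L.
$$
It remains to let first $\ep\to0$ and then $L\to\infty$.
\end{proof}

\subsection{Almost invariant measures on flags}
The next lemma is a quantitative form of the invariance principle of
Furstenberg, Ledrappier and Avila--Viana (\cite{Le}, \cite{AV}). We prove it by
the method of entropy increments (\cite{KV}).

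\begin{lemma}\label{flags}
There is a constant $C_3$, depending only on $n$, such that
$$
\inf_\nu\on{def}(\nu)\le C_3\sqrt\lambda.
$$
\end{lemma}
\begin{proof}
Let $G_1$ be the group of real $n\times n$ matrices of determinant $\pm1$, with
Haar measure $dA$. For an invertible matrix $A$ put
$$
\ell(A)=\log(\|A\|\,\|A^{-1}\|),\qquad \bar A=|\det A|^{-1/n}A\in G_1.
$$
The function $\ell$ is subadditive, and $\ell(\bar A)=\ell(A)$. The Haar measure
of $\{\ell\le t\}\subset G_1$ grows at most exponentially in $t$. So we may fix
$C_4=C_4(n)$ such that $e^{-C_4\ell}$ is integrable on $G_1$.

Extend the walk to $T\times G_1$ by letting the letter $s$ act as
$(x,A)\mapsto(sx,\overline{Ds(x)}A)$. Start with the density
$\phi_0(x,A)=\phi(A)$, where $\phi$ is a bounded probability density with
compact support. By \eqref{balance}, the density $\phi_k$ at time $k$ with
respect to $dx\,dA$ satisfies
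$$
\phi_{k+1}(x,\cdot)=\sum_sp_s(x)\phi^s_k(x,\cdot),\qquad
\phi_k^s(x,A)=\phi_k(sx,\overline{Ds(x)}A).
$$
Each $\phi_k(x,\cdot)$ is a probability density on $G_1$. For fixed $k$ these
densities are bounded and have a common compact support. Put
$$
\mathcal E_k=-\iint\phi_k\log\phi_k\,dA\,dx.
$$
Compare $\phi_k(x,\cdot)$ with the density proportional to $e^{-C_4\ell}$.
Relative entropy is nonnegative, so by \eqref{ak}
\begin{equation}\label{Ek}
\mathcal E_k\le C_4\iint\ell\,\phi_k\,dA\,dx+O(1)\le2C_4\lambda_k+O(1).
\end{equation}

By \eqref{balance} and the invariance of $dA$, the entropies of the densities
$\phi^s_k(x,\cdot)$, averaged with the weights $p_s(x)\,dx$, give
$\mathcal E_k$. Hence, by Pinsker's inequality,
\begin{multline*}
d_k:=\mathcal E_{k+1}-\mathcal E_k
=\sum_s\int p_s\int\phi_k^s\log\frac{\phi_k^s}{\phi_{k+1}}\,dA\,dx\\
\ge\frac12\sum_s\int p_s\,\|\phi_k^s-\phi_{k+1}\|_{L^1(G_1)}^2\,dx.
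\end{multline*}
Now $\phi_k^1=\phi_k$ and $p_1\ge\frac12$. So the triangle and Cauchy--Schwarz
inequalities give
$$
\sum_s\int p_s\,\|\phi_k^s-\phi_k\|_{L^1(G_1)}\,dx\le3\sqrt{2d_k}.
$$

Let $\nu_x$ be the image of $\phi_k(x,A)\,dA$ under the map $A\mapsto A\xi_0$
from $G_1$ to $Y$. The image of $\phi^s_k(x,A)\,dA$ is
$(Ds(x)^{-1})_*\nu_{sx}$. Therefore $\on{def}(\nu)\le3\sqrt{2d_k}$. Finally,
$\inf_kd_k\le2C_4\lambda$ by \eqref{Ek}.
\end{proof}

\subsection{The proof of the main results}

\begin{theorem}\label{main}
Let $\F$ be a foliation of codimension $n$ on a closed manifold $V$, and suppose
that $h(\F)=0$. Then $\Delta(c)=0$ for every residual cocycle
$c\in C^*(W_n,K)$. In particular, a foliation of any codimension with nonzero
Godbillon--Vey class has positive entropy.
\end{theorem}
\begin{proof}
It suffices to consider the cocycles \eqref{c}. Let $\psi$ be a closed form as
in section \ref{cocycles}. For $r=1$, Corollary \ref{estimates} and Theorem
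\ref{jacobian} give
$$
\Bigl|\int_V\Delta(c)\wedge\psi\Bigr|\le Ch.
$$
For $r\ge2$, Corollary \ref{estimates}, Lemma \ref{flags} and Theorem
\ref{exponent} give
$$
\Bigl|\int_V\Delta(c)\wedge\psi\Bigr|\le CC_3\sqrt\lambda\le CC_3\sqrt h.
$$
If $h(\F)=0$, then $h=0$. Hence these integrals vanish for all $\psi$, and
$\Delta(c)=0$.
\end{proof}

The description of the Vey basis in \ref{residual} gives the following.

\begin{corollary}\label{two}
If $\F$ has codimension $2$ and $h(\F)=0$, then $\Delta$ vanishes on
$H^m(W_2,\on O(2))$ for every $m>4$.
\end{corollary}

Let $M$ be a closed oriented $n$-dimensional manifold. Descent followed by
integration over $M$ assigns to an $m$-cocycle $c$ of $C^*(W_n,K)$ a class
$$
c_M\in H^{m-n}(\on{Diff}_+M,\R)
$$
(\cite{Bo}, \cite{Lo}). Its value on a flat $M$-bundle is, up to sign, the fibre
integral of $\Delta(c)$. The entropy of a finitely generated group
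$\Gamma\subset\on{Diff}_+M$ is defined as in \ref{pseudo}, with $M$ in place of
$T$ and a finite symmetric generating set containing $1$ in place of $\Sigma$.

\begin{corollary}\label{groups}
Let $\Gamma\subset\on{Diff}_+M$ be finitely generated and of zero entropy. Then,
for every residual cocycle $c$, the restriction of $c_M$ to $\Gamma$ is zero.
\end{corollary}
\begin{proof}
By Thom's theorem, $H_{m-n}(\Gamma,\R)$ is spanned by the images of the
fundamental classes of closed oriented manifolds. For such a manifold let $V$ be
the total space of the associated flat $M$-bundle. Its horizontal foliation has
a regular atlas in which the $T_a$ are coordinate balls of $M$ and the $g_{ab}$
are restrictions of finitely many elements of $\Gamma$. A
$(k,\ep)$-separated subset of $T_a$ is then $(C_5k,\ep/C_5)$-separated for
$\Gamma$, where $C_5$ is a fixed integer. Hence $h=0$, and
$\int_V\Delta(c)=0$ by Theorem \ref{main}.
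\end{proof}

It remains open whether zero entropy forces the vanishing of the nonresidual
classes of $H^*(W_n,\on O(n))$ in degrees greater than $2n$. The first of them
is the class of $\Lambda_3\wedge\Psi_2$ for $n=3$. For such a class the descent
involves transverse derivatives of the metrics, and a measurable family of flags
gives no control of these.

\begin{example}
Let $c=\beta\wedge\Psi_1^n$ with $\beta=-\frac12d\log\det$, so that $\Delta(c)$
is a nonzero multiple of the Godbillon--Vey class. The proof of Corollary
\ref{estimates} gives the constant explicitly:
$$
\Bigl|\int_V\Delta(c)\wedge\psi\Bigr|\le
h\,\sum_{a\ne a'}\int_V|\rho_a\,d\rho_{a'}\wedge\Psi\wedge\psi|.
$$
Thus a nonzero Godbillon--Vey number yields a computable positive lower bound
for the entropy of the holonomy pseudogroup.
\end{example}

\begin{example}
Consider a flat bundle of closed oriented surfaces over a closed oriented
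manifold, and let $e$ be the Euler class of its vertical tangent bundle. The
class $e$ comes from a $2$-cocycle of $C^*(W_2,\on{SO}(2))$ which, modulo $c^1$
and $c^2$, is an invariant $2$-form on $X$. The class $e^2=p_1$ comes from a
linear combination of $\Psi_1^2$ and $\Psi_2$. Hence $e^3$ is residual. Its
fibre integral is the second Miller--Morita--Mumford class. Therefore this class
vanishes rationally whenever the holonomy group of the bundle has zero entropy.
\end{example}

\end{document}
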